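\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem*{introrem}{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hm}{\widehat{\mathfrak{m}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\quo}{\operatorname{quo}}
\newcommand{\bquo}{\overline{\operatorname{quo}}}
\newcommand{\rem}{\operatorname{rem}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Spec}{\operatorname{Spec}}
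\newcommand{\id}{\operatorname{id}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Normal forms and formal conjugacies\\ of non-invertible contracting germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give convergent normal forms for all contracting rigid germs, in any dimension and for any internal action, and more generally for all dominant contracting germs. Every component of the germ is normalized. Under a non-degeneracy condition, which holds for all dominant superattracting germs, normalizing coordinates are determined by a finite jet and every formal conjugacy converges. This proves a conjecture of \'Ecalle for dominant germs. Without dominance the conjecture is false.
\end{abstract}

\section*{Introduction}

We study the conjugacy classes of analytic germs $f:(\C^d,0)\to(\C^d,0)$ that are \emph{contracting}: the spectrum of $df_0$ lies in the open unit disc. For invertible germs the Poincar\'e--Dulac theorem gives a polynomial normal form, and formal conjugacies converge (see \cite{St,RR}). For non-invertible germs there is a general formal procedure \cite{AR}, while the known analytic results concern special classes, such as the germs conjugate to a non-degenerate homogeneous map \cite{BEK}.

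The best understood class is that of \emph{rigid} germs, for which the critical sets of all the iterates together form a simple normal crossing divisor $\mathcal C(f^\infty)$. Favre \cite{Fa} introduced them and classified them in dimension $2$. The matrix of $f^*$ on the components of $\mathcal C(f^\infty)$ is called the \emph{internal action}. When it is injective, Ruggiero \cite{R13} proved in every dimension that $f$ is conjugate to
\[
(x,y,z)\mapsto\big(\sigma(x),\ \beta x^Ey^D(1+g(x)),\ h(x,y,z)\big),
\]
with $\sigma$ in Poincar\'e--Dulac normal form and $g$ a polynomial made of \emph{secondary resonant} monomials. This theorem leaves $h$ arbitrary (it is simplified in \cite[Section 4]{R13} when $z$ is a single variable), and gives no uniqueness. The classification has remained incomplete already in dimension $3$; see \cite[Section 5]{R13} and \cite[(OP11)]{Ab}.

A related problem concerns \emph{superattracting} germs, those with $df_0$ nilpotent. As reported in \cite{R15}, \'Ecalle conjectured that their formal and analytic classifications agree in every dimension. The analogue in one variable and positive characteristic is proved in \cite{R15}.

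In this paper we remove the injectivity and rigidity assumptions from Ruggiero's theorem, we normalize $h$, and we prove uniqueness and convergence results that decide \'Ecalle's conjecture.

\medskip

We work over an algebraically closed field $\K$, complete for a non-trivial absolute value; the main case is $\K=\C$. A germ is \emph{dominant} if $\det df\not\equiv0$. A \emph{contracting pair} $(f,W)$ consists of a dominant contracting germ and a possibly empty simple normal crossing divisor $W=\{w_1\cdots w_q=0\}$, such that each $w_i\circ f$ is a unit times a monomial in $w_1,\dots,w_q$. \emph{If $W\ne\emptyset$ we assume $\operatorname{char}\K=0$.} The two basic examples are a contracting rigid germ with $W=\mathcal C(f^\infty)$, and any dominant contracting germ with $W=\emptyset$.

\begin{introthm}\label{thm:A}
Let $(f,W)$ be a contracting pair, for instance a contracting rigid germ with arbitrary internal action. For every large $N$, the germ $f$ is analytically conjugate to
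\begin{equation}\label{eq:nf}
(x,y,z)\mapsto\Big(\sigma(x),\ \beta u^Cy^D\big(1+g(x)\big)e^{\gamma(x,y,z)},\ h(x,y,z)\Big),
\end{equation}
where
\begin{itemize}
\item $x\in\K^s$, $y\in\K^p$, $z\in\K^{d-s-p}$ and $W=\{u_1\cdots u_ry_1\cdots y_p=0\}$, the $u_i$ being linear forms in $x$ that $\sigma$ permutes up to constant factors;
\item $\sigma$ is a polynomial in Poincar\'e--Dulac normal form, whose eigenvalues $\lambda_1,\dots,\lambda_s$ at $0$ are the non-zero eigenvalues of $df_0$;
\item $\beta\in(\K^*)^p$, the matrices $C$ and $D$ have entries in $\N$, and $g$ contains only secondary resonant monomials, that is, $x^a$ with $a\neq0$ and $\lambda^a\in\Spec D$;
\item $\gamma(0)=0$ and $\gamma$ takes values in $V_0=\ker D^p$;
\item $F=(\gamma,h)$ contains no monomial of degree $\ge N$ that belongs to the diagram $\Delta$.
\end{itemize}
\end{introthm}

Here vectors are columns, products and exponentials are taken coordinatewise, and $(y^D)_i=\prod_jy_j^{D_{ij}}$. To define $\Delta$, put $V=V_0\oplus\K^{d-s-p}$ and let $J$ be the Jacobian matrix of the last two components of \eqref{eq:nf} in the coordinates $(\log y,z)$. Then $\Delta$ is the set of initial monomials of the series $J\varphi$, where $\varphi$ ranges over the $V$-valued convergent series. The monomial order is fixed in Section~\ref{sec:div}.

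\begin{introrem}
If the internal action is injective then $\gamma=0$, and the first four items give back Ruggiero's theorem. The last item is new in that case too.

The \emph{logarithmic Jacobian}
\[
\Jac_Wf=\det df\cdot\prod_{i=1}^q\frac{w_i}{w_i\circ f}
\]
is analytic, and $\Delta$ contains all multiples of its initial monomial. So $F$ is determined by a polynomial and finitely many functions of at most $d-1$ variables. For a rigid germ, $\Jac_Wf$ is a unit times a monomial in $u$ and $y$.
\end{introrem}

We call \eqref{eq:nf} a \emph{normal form of level $N$} (see Definition~\ref{def:prep} for some further conventions). The pair is \emph{non-degenerate} if $\Jac_Wf$ does not vanish identically on the strong stable manifold $\{x=0\}$. Invertible germs and dominant superattracting germs are non-degenerate. A rigid germ is non-degenerate exactly when no periodic component $\{u_i=0\}$ divides $\Jac_Wf$.

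The next theorem shows that only a finite-dimensional ambiguity is left in \eqref{eq:nf}, as in the invertible case.

\begin{introthm}\label{thm:B}
Let $(f,W)$ be a normal form of level $N$. There is $N_1$ with the following property. Call $\Phi$ \emph{admissible} if it preserves $W$, agrees with the identity up to terms of order $\ge N_1$, and $\Phi^{-1}\circ f\circ\Phi$ is a convergent normal form of level $N$ for the same splitting $(x,y,z)$.
\begin{enumerate}
\item[(i)] If $(f,W)$ is non-degenerate, the identity is the only admissible formal diffeomorphism.
\item[(ii)] In all cases, an analytic family $(\Phi_\tau)_{\tau\in(\K,0)}$ of admissible diffeomorphisms with $\Phi_0=\id$ is constant.
\end{enumerate}
\end{introthm}

\begin{introthm}\label{thm:C}
Let $(f,W)$ and $(f',W')$ be contracting pairs, the first one non-degenerate. Every formal diffeomorphism $\Phi$ with $f\circ\Phi=\Phi\circ f'$ and $\Phi^{-1}(W)=W'$ converges.
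\end{introthm}

\begin{introcor}\label{cor:D}
Every formal conjugacy converges
\begin{enumerate}
\item[(i)] between two dominant superattracting germs, in any dimension and over any complete valued field;
\item[(ii)] between two contracting rigid germs in characteristic $0$, provided that no periodic component divides the logarithmic Jacobian.
\end{enumerate}
\end{introcor}

Thus \'Ecalle's conjecture holds for dominant germs. Example~\ref{ex:gab} disproves it for non-dominant germs of $(\C^4,0)$. Rigid germs are dominant, so (i) also answers \cite[Question 7.4]{R15} positively. From Theorem~\ref{thm:B} we deduce that rigid germs have no polynomial normal forms in dimension $2$ and positive characteristic, which answers \cite[Question 7.3]{R15} negatively.

For degenerate pairs Theorem~\ref{thm:C} can fail (Example~\ref{ex:enoki}). We do not determine for which of them it does, and our only uniqueness statement for them is Theorem~\ref{thm:B}(ii).

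\medskip

The usual proofs of convergence pull the error back along the orbit, which requires control of $(df^n)^{-1}$. We invert $J$ only once, by analytic division. This costs a fixed number of orders, and composition with $f$ makes up for the loss on series of high order. The division theorem is due to Grauert and Hironaka (see \cite{Gr,HM}); we include the short proof of the version we need. Division is a familiar source of convergent normal forms in singularity theory, see \cite{HM} and \cite[Section 6.2]{Sto}, and a fixed loss caused by a Jacobian is also the theme of Tougeron's implicit function theorem \cite{To}. The splitting $(x,y,z)$ and the secondary resonances come from \cite{R13}.

\medskip

Section~\ref{sec:res} treats the resonances and gives the first four items of Theorem~\ref{thm:A}. Section~\ref{sec:div} sets up the division and the conjugacy relation. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:nf}, and Theorem~\ref{thm:C} in Section~\ref{sec:formal}. Section~\ref{sec:low} is about rigid germs in dimensions $2$ and $3$.

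\section{Resonances}\label{sec:res}

\subsection{Resonant Functions}

We write $\OO$ for the ring of convergent series, $\m$ for its maximal ideal, and $\widehat\OO$, $\hm$ for their completions. For a polyradius $\rho$ we set $\norm{\sum\varphi_aw^a}=\sum|\varphi_a|\rho^a$. The series of finite norm form a Banach algebra. The norm of a vector is the sum of the norms of its components in a fixed basis.

The following lemma is a form of the classical Poincar\'e--Dulac argument.

\begin{lem}\label{lem:fit}
Let $f$ be contracting, let $\lambda_1,\dots,\lambda_s$ be the non-zero eigenvalues of $df_0$, and let $\mu\in\K^*$.
\begin{enumerate}
\item[(a)] There are $f^*$-invariant splittings $\m=E_\mu\oplus E'_\mu$ and $\hm=E_\mu\oplus\widehat E'_\mu$, with the same first summand, such that $f^*-\mu$ is nilpotent on $E_\mu$ and bijective on the second summands. The projection onto $E_\mu$ preserves every $\m^k$.
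\item[(b)] $E_\mu$ maps onto the generalized $\mu$-eigenspace of $\m/\m^2$. If $x_i\in E_{\lambda_i}$, $i=1,\dots,s$, have independent differentials, then the finitely many monomials $x^a$ with $a\ne0$ and $\lambda^a=\mu$ form a basis of $E_\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $df_0$ in triangular form. There are then $\theta<1$ and a polyradius such that $\norm{w_i\circ f}\le\theta\norm{w_i}$ for all $i$, for this polyradius and all its smaller multiples. Take $N\ge2$ with $\theta^N<|\mu|$. On series of order $\geq N$ the operator $f^*$ has norm at most $\theta^N$, so $T=f^*-\mu$ is bijective on $\m^N$. The non-zero eigenvalues of $f^*$ on $\m^k/\m^{k+1}$ are the $\lambda^a$ with $|a|=k$, so $T$ is also bijective on $\hm^N$.

Hence for large $k$ the kernel of $T^k$, computed in $\m$ or in $\hm$, maps isomorphically onto the generalized $\mu$-eigenspace of $\m/\m^N$, and the image of $T^k$ is the preimage of the invariant complement. This gives the splittings. The projection kills $\m^N$ and is a polynomial in $f^*$ modulo $\m^N$, so it preserves each $\m^k$.

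We also get the first claim of (b), and $\dim E_\mu=\#\{a\neq0:\lambda^a=\mu\}$. Since $E_\mu E_{\mu'}\subset E_{\mu\mu'}$, the monomials in (b) lie in $E_\mu$, and they are independent.
\end{proof}

In particular $x\circ f=\sigma(x)$ with $\sigma$ in Poincar\'e--Dulac normal form. The manifold $\{x=0\}$ is the common zero set of all the $E_\mu$, so it does not depend on any choice.

\subsection{Prepared Germs}

Let $V_\mu\subset\K^p$ be the generalized eigenspaces of $D$, and put $\mathcal S=\bigoplus_{\mu\ne0}E_\mu\otimes V_\mu$. We write $t=(y,z)\in\K^n$, with $n=d-s$.

\begin{defi}\label{def:prep}
A pair is \emph{prepared} if it has the form \eqref{eq:nf}, satisfies the first four items of Theorem~\ref{thm:A}, and moreover:
\begin{itemize}
\item $x_i\in E_{\lambda_i}$, and the linear part of $\sigma_i-\lambda_ix_i$ involves only the $x_j$ with $j<i$;
\item the linear part of $(t_i\circ f)(0,t)$ involves only the $t_j$ with $j<i$;
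\item $g\in\mathcal S$.
\end{itemize}
A \emph{normal form of level $N$} is a prepared pair that also satisfies the last item of Theorem~\ref{thm:A}.
\end{defi}

\begin{prop}\label{prop:prep}
Every contracting pair is analytically conjugate to a prepared one.
\end{prop}

\begin{proof}
\step{1} Draw an arrow from $i$ to $j$ when $w_i\circ f$ is a unit times $w_j$. Call $u$ the $w_i$ whose index lies on a cycle, and $y$ the others. Then $u\circ f=\alpha u^Be^{\vartheta}$, with $\alpha$ constant, $B$ a permutation matrix and $\vartheta$ vanishing at $0$. The eigenvalues $\mu$ of $B$ have absolute value $1$, so $E_\mu=0$. By Lemma~\ref{lem:fit} we can solve $\varphi\circ f-B\varphi=-\vartheta$. After replacing $u$ by $ue^\varphi$ we have $u\circ f=\alpha u^B$.

\step{2} The span of the $u_i$ has a basis of eigenfunctions of $f^*$. By Lemma~\ref{lem:fit}(b) we can complete it to a system $x$ that satisfies the first condition of Definition~\ref{def:prep}.

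The arrows between the $y_i$ form no cycle. So, after reordering $y$, the map $f^*$ is strictly triangular on $\operatorname{span}(du,dy)/\operatorname{span}(du)$. It is invertible on $\operatorname{span}(dx)$, hence $dx$ and $dy$ are independent at $0$. Since $f^*$ is nilpotent on $(\m/\m^2)/\operatorname{span}(dx)$, we can add coordinates $z$, with differentials in the generalized kernel of $f^*$, so that the second condition holds.

\step{3} Now $y\circ f=\beta u^Cy^De^G$ with $G\in\m\otimes\K^p$. Replacing $y$ by $ye^\varphi$ replaces $G$ by $G+L\varphi$, where $L\varphi=\varphi\circ f-D\varphi$. We have
\[
\m\otimes\K^p=\mathcal S\oplus\mathcal S'\oplus(\m\otimes V_0),\qquad\mathcal S'=\bigoplus_{\mu\ne0}E'_\mu\otimes V_\mu.
\]
On $E'_\mu\otimes V_\mu$ the operator $L$ is the difference of the bijection $f^*-\mu$ and the commuting nilpotent operator $D-\mu$. So $L$ is bijective on $\mathcal S'$.

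Let $\Pi$ be the projection onto $\mathcal S$. The self-map $g\mapsto\Pi G-\Pi(\log(1+g)-g)$ of $\mathcal S$ strictly raises the order of differences, and $\mathcal S$ consists of polynomials of bounded degree. So it has a fixed point $g$, and $\Pi\log(1+g)=\Pi G$. Therefore $G+L\varphi=\log(1+g)+\gamma$ for some $\varphi\in\mathcal S'$ and $\gamma\in\m\otimes V_0$. This change of $y$ does not affect the linear part.
\end{proof}

\section{Division}\label{sec:div}

\subsection{Division Lemma}

Fix rationally independent numbers $2>\omega_1>\dots>\omega_d>1$. For a monomial $x^at^b$ put $\wt a=\sum\omega_ia_i$, its \emph{$x$-weight}, and $\wt b=\sum\omega_{s+i}b_i$. We order the vector monomials $x^at^be_j$ lexicographically by $(\wt a,\wt b,j)$. This is a well-ordering compatible with multiplication. The smallest monomial of a series $v\neq0$ is denoted by $\ini(v)$.

Given $\Lambda\ge2$, let $\nu$ be the order function with $\nu(x^at^be_j)=\Lambda\wt a+\wt b$. Let $\norm\cdot_\eps$ be the norm in which a monomial $m$ has size $\eps^{\nu(m)}$, where $0<\eps<1$. On series in $t$ alone, neither depends on $\Lambda$.

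\begin{lem}\label{lem:div}
Let $J$ be a $k\times k$ matrix over $\OO$ with $\det J\ne0$, and set $\Delta(J)=\{\ini(J\varphi):0\ne\varphi\in\OO^k\}$. There are constants $\Lambda\geq2$, $c\geq0$, $M$, $\eps_0$ and linear operators $\quo$, $\rem$ on $\widehat\OO^k$ such that:
\begin{enumerate}
\item[(a)] $v=J\quo(v)+\rem(v)$, and $\rem(v)$ has no monomial in $\Delta(J)$;
\item[(b)] $\nu(\quo v)\ge\nu(v)-c$ and $\nu(\rem v)\ge\nu(v)$;
\item[(c)] $\norm{\quo v}_\eps\le M\eps^{-c}\norm v_\eps$ and $\norm{\rem v}_\eps\le M\norm v_\eps$ for $\eps\le\eps_0$;
\item[(d)] $\quo(J\varphi)=\varphi$, and $\quo(v)=0$ if $v$ has no monomial in $\Delta(J)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Dickson's lemma, $\Delta(J)$ is the set of multiples of finitely many monomials $m_i$. Choose convergent $\varphi_i$ with $J\varphi_i=m_i+\tau_i$, where all monomials of $\tau_i$ exceed $m_i$. For $\Lambda$ large, a monomial of $\tau_i$ either has $\nu>\nu(m_i)$, or differs from $m_i$ only by a larger index $j$. Give $e_j$ the size $\eta^j$, with $\eta$ small and fixed; this changes the norms by bounded factors. Then $\norm{\tau_i}_\eps\le\frac12\norm{m_i}_\eps$ for all small $\eps$.

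Write each $m\in\Delta(J)$ in one way as $m=w^\alpha m_i$, and put $q(m)=w^\alpha\varphi_i$, $r(m)=0$, $S(m)=-w^\alpha\tau_i$. For $m\notin\Delta(J)$ put $q(m)=S(m)=0$ and $r(m)=m$. Then $\id=Jq+r+S$. The operator $S$ strictly raises $(\nu,j)$ and has norm at most $\frac12$. So $\sum_lS^l$ converges both formally and in norm. The operators $\quo=q\sum S^l$ and $\rem=r\sum S^l$ satisfy (a), (b), (c) with $c=\max\nu(m_i)$, as well as the second claim of (d).

If $\varphi$ converges, then $J(\varphi-\quo J\varphi)=\rem(J\varphi)$ has no monomial in $\Delta(J)$, so it is zero, and $\quo J\varphi=\varphi$. By (b) this extends to formal $\varphi$.
\end{proof}

\subsection{Conjugacy Relation}

Let $f$ be prepared. For $\xi=(\xi',\xi'')\in\K^p\times\K^{n-p}$ put $t\oplus\xi=(ye^{\xi'},z+\xi'')$. For $\varphi,R\in\hm^2\otimes\K^n$ define
\[
\Phi_\varphi=(x,\ t\oplus\varphi),\qquad f_R=\big(\sigma,\ (t\circ f)\oplus R\big).
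\]
If $R$ is convergent and $V$-valued, then $f_R$ is the prepared germ with $F+R$ in place of $F$.

Let $\nabla F$ be the matrix with columns $y_i\,\partial F/\partial y_i$ and $\partial F/\partial z_i$, and set
\[
J=\begin{pmatrix}D&0\\0&0\end{pmatrix}+\nabla F,\qquad Q(\varphi)=F(x,t\oplus\varphi)-F-(\nabla F)\varphi.
\]
For each $\varphi$ there is a unique $R$ with $f\circ\Phi_\varphi=\Phi_\varphi\circ f_R$. Substitution in \eqref{eq:nf} shows that this relation is equivalent to
\begin{equation}\label{eq:conj}
J\varphi+Q(\varphi)=R+\varphi\circ f_R.
\end{equation}
The order of $R$ is at least that of $\varphi$. The series $Q(\varphi)$ is $V$-valued. The matrix $J$ preserves $\OO\otimes V$, and it induces the invertible map $D$ on $\K^n/V=\K^p/V_0$. Let $J_V$ be its restriction to $\OO\otimes V$. We fix a basis $(e_j)$ of $V$ and define $\Delta=\Delta(f)=\Delta(J_V)$.

By the chain rule, $\Jac_Wf$, $\det J$ and $\det J_V$ agree up to units. The identity $J_V\operatorname{adj}J_V=\det J_V$ shows that $\Delta$ contains all multiples of $\ini(\Jac_Wf)e_j$, for every $j$.

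A bar denotes restriction to $\{x=0\}$, and $\bar f$ is the induced self-map in the variables $t$. Non-degeneracy means that $\det\bar J\ne0$.

\begin{lem}\label{lem:diag}
\begin{enumerate}
\item[(a)] If $f$ is non-degenerate, then $\Delta=\{x^am:a\in\N^s,\ m\in\Delta(\bar J_V)\}$.
\item[(b)] Let $\varphi,R\in\m^2\otimes V$ satisfy \eqref{eq:conj}. Then $\Delta(f_R)=\Delta(f)$. If $f$ is non-degenerate, $\varphi$ may be formal.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $x^a\varphi_a(t)$ is the part of $\varphi$ of least $x$-weight, then $x^a\bar J\varphi_a\ne0$ is that of $J\varphi$.

(b) Let $J'$ be the matrix attached to $f_R$. Applying $\nabla$ to \eqref{eq:conj} gives
\[
(J\circ\Phi_\varphi)(I+\nabla\varphi)=\big(I+(\nabla\varphi)\circ f_R\big)J'.
\]
Both matrices of the form $I+\cdots$ equal $I$ at $0$ and preserve $\OO\otimes V$. So they act bijectively on it and preserve initial monomials. Composition with $\Phi_\varphi$ also preserves initial monomials, because every monomial of degree $\geq2$ exceeds every $t_i$. Hence $\Delta(J'_V)=\Delta(J_V)$.

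If $\varphi$ is formal, restrict the same identity to $x=0$. In the variables $t$ alone, truncation shows that formal and convergent multiples of $\bar J_V$ have the same initial monomials. We conclude by (a).
\end{proof}

We collect the estimates used below. Fix $\theta$ with $\max|\lambda_i|<\theta<1$, and $\kappa\in(1,2)$ with $\kappa\omega_1<2$ and $\kappa\omega_i<\omega_{i-1}$ for $i\geq2$. The triangularity conditions in Definition~\ref{def:prep} show that $x^a\circ f-\lambda^ax^a$ has $x$-weight $>\wt a$. They also give, for small $\eps$, every coordinate $w_i$ of $(x,t)$ and every series $\psi(t)$,
\begin{gather}
\norm{w_i\circ f}_\eps\le\theta\norm{w_i}_\eps,\label{eq:E1}\\
\nu(\psi\circ\bar f)\ge\kappa\nu(\psi),\qquad\norm{\psi\circ\bar f}_\eps\le\eps^{(\kappa-1)\nu(\psi)}\norm\psi_\eps.\label{eq:E2}
\end{gather}
The same holds for every convergent $f_R$, which has the same linear part as $f$.

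Finally, $Q(\varphi)$ is a convergent series in $(x,t,\varphi)$ of order at least $2$ in $\varphi$. So
\begin{equation}\label{eq:E3}
\begin{aligned}
\nu\big(Q(\varphi)-Q(\psi)\big)&\ge\min\{\nu(\varphi),\nu(\psi)\}+\nu(\varphi-\psi),\\
\norm{Q(\varphi)-Q(\psi)}&\le M_1\max\{\norm\varphi,\norm\psi\}\,\norm{\varphi-\psi}.
\end{aligned}
\end{equation}
The second line holds for $\norm\varphi,\norm\psi\le\eta_1$, with $M_1$ and $\eta_1$ uniform over all small polyradii.

\section{Normal Forms}\label{sec:nf}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:prep} we may assume that $f$ is prepared. Apply Lemma~\ref{lem:div} to $J_V$. Fix $\eps\le\eps_0$ so small that $\norm F_\eps<\infty$ and that \eqref{eq:E1} and \eqref{eq:E3} hold. All norms in this proof are $\norm\cdot_\eps$.

\step{1} Let $v_{\ge N}$ and $v_{<N}$ denote the parts of $v$ of degree $\ge N$ and $<N$. For $V$-valued $\varphi$ and $R$ put
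\[
P=Q(\varphi)-\varphi\circ f_R,\qquad v=(F+P)_{\ge N},\qquad\Theta(\varphi,R)=\big(-\quo v,\ P-v+\rem v\big).
\]
At a fixed point of $\Theta$ we have $R=P-J\quo v=P+J\varphi$, which is \eqref{eq:conj}. We also have $F+R=(F+P)_{<N}+\rem v$, which has no monomial of degree $\ge N$ in $\Delta(f)$. By Lemma~\ref{lem:diag}(b), $f_R$ is then a normal form of level $N$. So it suffices to find a convergent fixed point of order at least $2$.

\step{2} By Lemma~\ref{lem:div}(b) there are integers $k_N\le N$, tending to infinity, such that $\quo v$ and $\rem v$ have order $\ge k_N$ whenever $v$ has order $\ge N$. Let $X$ be the complete metric space of pairs $(\varphi,R)$ of $V$-valued series of order $\ge k_N$ with $\norm\varphi+\norm R\le\eta$. The map $\Theta$ preserves the condition on the order.

Fix $\theta_1\in(\theta,1)$. For $\eta$ small, $\norm{w_i\circ f_R}\le\theta_1\norm{w_i}$ on $X$, and $w_i\circ f_R$ is a Lipschitz function of $R$. So a scalar monomial $m$ of degree $k$ satisfies
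\[
\norm{m\circ f_R}\le\theta_1^k\norm m,\qquad\norm{m\circ f_R-m\circ f_{R'}}\le M_2k\theta_1^{k-1}\norm m\norm{R-R'}.
\]
Together with \eqref{eq:E3} and Lemma~\ref{lem:div}(c), this shows that $\Theta$ is Lipschitz on $X$ with constant $M_3(\eta+\theta_1^{k_N})$. Here $M_3$ depends on $\eps$, but not on $\eta$ or $N$.

Choose $\eta$ with $M_3\eta\le\frac14$. For large $N$ we have $M_3\theta_1^{k_N}\le\frac14$, and also $\norm{\Theta(0,0)}\le\eta/2$ because $\norm{F_{\ge N}}\to0$. Then $\Theta$ is a contraction of $X$ into itself.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Phi$ be admissible and $f'=\Phi^{-1}\circ f\circ\Phi$. We take $N_1>N$ and increase it finitely many times, in a way that depends only on $f$.

\step{1} We reduce to \eqref{eq:conj}. The series $x_i\circ\Phi$ lies in the space $E_{\lambda_i}$ of $f'$. By Lemma~\ref{lem:fit} it is a polynomial of bounded degree, so it equals $x_i$. Since $\Phi$ preserves $W$, we get $\Phi=\Phi_\varphi$ and $f'=f_R$, with $\varphi$ and $R$ of order $\ge N_1-1$.

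Let $g',\gamma',h'$ be the data of $f'$. Then
\[
R=\Big(\log\frac{1+g'}{1+g}+\gamma'-\gamma,\ h'-h\Big).
\]
If $g'\ne g$, the lowest homogeneous part of $g'-g$ has bounded degree and is non-zero modulo $V_0$. This contradicts the order of $R$. So $g'=g$, and $R$ is $V$-valued.

Modulo $V$, equation \eqref{eq:conj} now reads $D\varphi=\varphi\circ f'$. So the components of $\varphi$ modulo $V$ lie in the sum of the spaces $E_\mu$ of $f'$, for $0\neq\mu\in\Spec D$. They are polynomials of bounded degree, hence zero. Thus $\varphi$ is $V$-valued.

In both cases (i) and (ii), Lemma~\ref{lem:diag}(b) gives $\Delta(f')=\Delta$. Since $R=F'-F$ has order $\geq N$, it has no monomial in $\Delta$.

\step{2} We prove (i). Write $\varphi=\sum x^a\varphi_a(t)$ and $R=\sum x^aR_a(t)$. Let $\bquo$ and $c$ be given by Lemma~\ref{lem:div} for $\bar J_V$. By Lemma~\ref{lem:diag}(a), $\bquo(R_a)=0$ for all $a$. Fix $\nu_0>c/(\kappa-1)$, and let $H$ be the space of $V$-valued formal series in $t$ with $\nu\ge\nu_0$.

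Restricting \eqref{eq:conj} to $x=0$ gives $\bar\varphi=\bquo(\bar\varphi\circ\bar f_R-\bar Q(\bar\varphi))$. So $\nu(\bar\varphi)\ge\kappa\nu(\bar\varphi)-c$, by \eqref{eq:E2} and \eqref{eq:E3}. For $N_1$ large we have $\bar\varphi\in H$, and this forces $\bar\varphi=0$. Then $\bar R=0$ and $\bar f_R=\bar f$.

Suppose $\varphi\ne0$, and take $a\neq0$ of least weight with $\varphi_a\ne0$. The coefficient of $x^a$ in \eqref{eq:conj} gives $\bar J\varphi_a=R_a+\lambda^a\varphi_a\circ\bar f$. Hence
\[
\varphi_a=\lambda^aT\varphi_a,\qquad\text{where } T\psi=\bquo(\psi\circ\bar f).
\]
The operator $T$ strictly raises $\nu$ on $H$, so $\varphi_a\notin H$. Therefore $\lambda^{-a}$ is an eigenvalue of $T$ on the finite-dimensional quotient by $H$. This bounds $|a|$ by a number $a_0$ depending only on $f$. But then $\nu(\varphi_a)\ge N_1-1-a_0$, so $\varphi_a\in H$ for $N_1$ large. This is a contradiction.

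\step{3} We prove (ii). Write $\Phi_\tau=\Phi_{\varphi_\tau}$, and suppose that $\varphi_\tau=\tau^k\psi+O(\tau^{k+1})$ with $k\ge1$ and $\psi\ne0$. The series $\psi$ converges and has order $\geq N_1-1$. The coefficient of $\tau^k$ in \eqref{eq:conj} shows that $J\psi-\psi\circ f$ has no monomial in $\Delta$. So $\psi=\quo(\psi\circ f)$, where $\quo$ refers to $J_V$.

Decrease $\eps_0$ so that \eqref{eq:E1} holds for all $\eps\le\eps_0$, and put $\theta_2=\theta^{1/(2\Lambda)}$. Then $\norm{w_i\circ f}_\eps\le\norm{w_i}_{\theta_2\eps}$, so
\[
\norm\psi_\eps\le M\eps^{-c}\norm\psi_{\theta_2\eps}\qquad(\eps\le\eps_0).
\]
Since $\norm\psi_\eps$ is finite for small $\eps$, finitely many applications of this inequality show that $\norm\psi_{\eps_0}<\infty$. One more gives $\norm\psi_{\eps_0}\le M\eps_0^{-c}\theta_2^{N_1-1}\norm\psi_{\eps_0}$, which is impossible for $N_1$ large.
\end{proof}

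\section{Formal Conjugacies}\label{sec:formal}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $f$ is prepared. Let $\bquo$, $c$, $M$ be given by Lemma~\ref{lem:div} for the full $n\times n$ matrix $\bar J$. Fix $N$ with $(\kappa-1)N>c+1$. Let $H$ be the space of $\K^n$-valued formal series in $t$ with $\nu\ge N$, and $B_\eps$ the space of series in $t$ with $\norm\cdot_\eps<\infty$.

The series $x_i\circ\Phi$ is a generalized eigenfunction of $f'$, so it converges by Lemma~\ref{lem:fit}(a). Each $y_i\circ\Phi$ is a convergent equation of a component of $W'$ times a formal unit. Truncating these units and $z\circ\Phi$, we get a convergent diffeomorphism $\Psi$ with $\Phi=\Phi_\varphi\circ\Psi$ and $\varphi$ of order $\ge N$. Then $\Psi\circ f'\circ\Psi^{-1}=f_R$, where $R$ converges and \eqref{eq:conj} holds. We must prove that $\varphi=\sum x^a\varphi_a(t)$ converges. We show first that $\bar\varphi$ converges, then that all the $\varphi_a$ converge on a common polydisc, and finally that the sum over $a$ converges.

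\step{1} By \eqref{eq:conj}, $\bar\varphi\in H$ is a fixed point of
\[
U(\psi)=\bquo\big(\bar R-\bar Q(\psi)+\psi\circ\bar f_R\big).
\]
By \eqref{eq:E2} and \eqref{eq:E3}, $\nu(U\psi-U\psi')\ge\nu(\psi-\psi')+1$ for $\psi,\psi'\in H$. So $U(H)\subset H$, and $\bar\varphi$ is the only fixed point in $H$.

The series $U(0)$ converges and lies in $H$, so $\norm{U(0)}_\eps=O(\eps^N)$. On the ball $\{\psi\in H:\norm\psi_\eps\le\eps^{N-1}\}$ the Lipschitz constant of $U$ is
\[
O\big(\eps^{N-1-c}+\eps^{(\kappa-1)N-c}\big),
\]
which tends to $0$ with $\eps$. For small $\eps$, $U$ is therefore a contraction of this ball into itself. Its fixed point is $\bar\varphi$, which thus converges.

If $s=0$, the proof is complete. Otherwise write $\Phi_\varphi=\Phi_\psi\circ\Phi_{\bar\varphi}$, where $\psi=(\varphi-\bar\varphi)\circ\Phi_{\bar\varphi}^{-1}$, and absorb $\Phi_{\bar\varphi}$ into $\Psi$. We may then assume that $\bar\varphi=0$. Consequently $\bar R=0$ and $\bar f_R=\bar f$.

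\step{2} Put $T\psi=\bquo(\psi\circ\bar f)$, and consider the norms
\[
\Big\|\sum x^av_a(t)\Big\|_{\delta,\eps}=\sum\delta^{\wt a}\norm{v_a}_\eps.
\]
Fix $\eps$ so small that:
\begin{itemize}
\item $\bquo$ is bounded on $B_\eps$, say by $M_4$;
\item $T$ has norm at most $\frac12$ on $H\cap B_\eps$, and $\norm{t_i\circ\bar f}_\eps<\theta\norm{t_i}_\eps$ for all $i$;
\item $J$, $R$ and $f_R$ have finite norm, and \eqref{eq:E3} holds, for all $\delta\le\eps$.
\end{itemize}
This is possible by Lemma~\ref{lem:div}(c) and \eqref{eq:E2}. As $\delta\to0$, the norms of $R$ and $J-\bar J$ tend to $0$, and eventually $\norm{w_i\circ f_R}_{\delta,\eps}\le\theta\norm{w_i}_{\delta,\eps}$ for all $i$.

We claim that $\varphi_a\in B_\eps$ for all $a$, and argue by induction on $\wt a$. Let $\chi$ be the part of $\varphi$ of $x$-weight $<\wt a$. It is a finite sum of terms $x^{a'}\varphi_{a'}$ with $a'\ne0$, so $\norm\chi_{\delta,\eps}\to0$ as $\delta\to0$. By \eqref{eq:conj}, the series $\bar J\varphi_a-\lambda^a\varphi_a\circ\bar f$ is the coefficient of $x^a$ in
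\[
R-J\chi-Q(\chi)+\chi\circ f_R.
\]
This expression has finite norm for small $\delta$. Hence $(1-\lambda^aT)\varphi_a\in B_\eps$.

Write $\varphi_a$ as a polynomial plus an element $\psi\in H$. Then $(1-\lambda^aT)\psi\in H\cap B_\eps$. The operator $1-\lambda^aT$ is injective on $H$, because $T$ strictly raises $\nu$ there, and it is bijective on $H\cap B_\eps$. So $\psi\in B_\eps$, which proves the claim.

\step{3} Let $\bquo$ act on each coefficient of $x^a$. Its norm is at most $M_4$ for every $\delta$, and \eqref{eq:conj} gives
\begin{equation}\label{eq:fix}
\varphi=\bquo\big(R-(J-\bar J)\varphi-Q(\varphi)+\varphi\circ f_R\big).
\end{equation}
Choose $k$ with $M_4\theta^k\le\frac14$, and let $\varphi^\flat$ be the part of $\varphi$ of degree $<k$ in $x$. Let $n_\alpha(\delta)$ be the norm of the part of $\varphi$ of $x$-weight $\le\alpha$. By Step 2, $n_\alpha(\delta)$ is finite and continuous in $\delta$. Both $n_\alpha(\delta)$ and $\norm{\varphi^\flat}_{\delta,\eps}$ tend to $0$ with $\delta$.

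The terms of $x$-weight $\le\alpha$ on the right of \eqref{eq:fix} depend only on the terms of $x$-weight $\le\alpha$ of $\varphi$. So for small $\delta$, as long as $n_\alpha\le\eta_1$,
\[
n_\alpha\le M_4\big(\norm R+\norm{\varphi^\flat}\big)+M_4\big(\norm{J-\bar J}+M_1n_\alpha+\theta^k\big)n_\alpha.
\]
Choose $\eta\le\eta_1$ with $M_4M_1\eta\le\frac14$. Then choose $\delta_0$ such that, for all $\delta\le\delta_0$, the above estimate applies,
\[
M_4\norm{J-\bar J}\le\tfrac14\quad\text{and}\quad M_4\big(\norm R+\norm{\varphi^\flat}\big)\le\eta/8.
\]
These choices do not depend on $\alpha$. For $\delta\le\delta_0$, the inequality $n_\alpha(\delta)\le\eta$ now implies $n_\alpha(\delta)\le\eta/2$. By continuity $n_\alpha(\delta_0)\le\eta/2$ for every $\alpha$. Hence $\norm\varphi_{\delta_0,\eps}\le\eta/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
For (i), extend scalars to a complete algebraically closed field and take $W=W'=\emptyset$. Here $s=0$, so non-degeneracy is just dominance.

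For (ii), the chain rule shows that a formal conjugacy matches the prime factors of $\det df^k$ with those of $\det df'^k$, for every $k$. So it maps $\mathcal C(f'^\infty)$ to $\mathcal C(f^\infty)$, and Theorem~\ref{thm:C} applies.
\end{proof}

\subsection{Counterexamples}

The first example is well known; it belongs to Favre's class $2$ \cite{Fa}. It shows that non-degeneracy cannot be omitted.

\begin{ex}\label{ex:enoki}
Let $0<|\lambda|<1$. The rigid germs $(\lambda x,xz+x)$ and $(\lambda x,xz)$ are degenerate. The first has a unique formal invariant graph over the $x$-axis, namely
\[
z=\zeta(x)=\sum_{k\ge1}\lambda^{-k(k+1)/2}x^k,
\]
and $z\mapsto z-\zeta(x)$ conjugates it to the second. They are not analytically conjugate, since $\zeta$ diverges while the second germ has the invariant curve $\{z=0\}$, transverse to its critical set.
\end{ex}

The second example shows that dominance cannot be omitted. It adapts Gabrielov's divergent relation between convergent series \cite{Ga}, which Shiota \cite{Sh} used in a similar way for the right-left equivalence of maps.

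\begin{ex}\label{ex:gab}
Let $\K=\C$ and $\iota(w_1,w_2)=w_1^2\,(1,w_2,e^{w_2})$. If $P\ne0$ is a homogeneous polynomial of degree $k$ in three variables, then $P\circ\iota=w_1^{2k}P(1,w_2,e^{w_2})\ne0$. So $\iota^*$ is injective on formal series.

By a dimension count there is a homogeneous $P_k$ of degree $k$, whose coefficients have moduli adding up to $1$, such that $P_k(1,w_2,e^{w_2})$ has order at least $k^2/2$. The norm of this series is at most $e^k$ at radius $1$, hence at most $e^k2^{-k^2/2}$ at radius $\frac12$. Therefore $G=\sum_{k\ge1}k!\,P_k$ diverges, while $G\circ\iota$ converges.

Consider the germs of $(\C^4,0)$ given by
\[
f(w)=\big(\iota(w_1,w_2),\ G\circ\iota(w_1,w_2)\big),\qquad f'(w)=\big(\iota(w_1,w_2),\ 0\big).
\]
Both have zero differential at $0$. Write $w'=(w_1,w_2,w_3)$. The formal diffeomorphism $\Phi=(w',w_4+G(w'))$ satisfies $\Phi\circ f'=f=f\circ\Phi$.

If $f$ and $f'$ were analytically conjugate, there would be a convergent $\psi$ with $d\psi_0\ne0$ and $\psi\circ f=0$. Since $\iota^*$ is injective, $\psi(w',G(w'))=0$. This forces $\partial\psi/\partial w_4\ne0$ at $0$, and the implicit function theorem would make $G$ convergent. So $f$ and $f'$ are formally but not analytically conjugate.
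\end{ex}

\section{Rigid Germs in Dimensions $2$ and $3$}\label{sec:low}

The table in \cite[Section 5]{R13} omits the germs with non-injective internal action, and leaves open the two cases in which $\mathcal C(f^\infty)$ is irreducible and $s+p=1$. Theorems~\ref{thm:A} and~\ref{thm:B} apply to all of them.

\begin{ex}
In the two open cases write $\mathcal C(f^\infty)=\{w=0\}$ and $\Jac_Wf=w^b\cdot\text{unit}$. Theorem~\ref{thm:A} conjugates $f$ to
\[
(w,z)\mapsto\Big(\beta w^m,\ P(w,z)+\sum_{k<b}w^kh_k(z)\Big),\qquad z\in\K^2,
\]
where $P$ is a polynomial map and the sum has no monomial in $\Delta$. If $m\ge2$, the germ is superattracting. Its normalizing coordinates are then determined by a finite jet, and its formal class determines its analytic class. If $m=1$, the germ is degenerate.
\end{ex}

\begin{ex}
The rigid germ $(x,y,z)\mapsto(\lambda x^a,\,x(1+y^2),\,xyz^2)$ of \cite[Section 5]{R13} has non-injective internal action. Its logarithmic Jacobian is $4ay^2/(1+y^2)$, so it is non-degenerate, even for $a=1$. Thus Theorem~\ref{thm:B}(i) applies to its normal forms, and Corollary~\ref{cor:D}(ii) applies to the germ.
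\end{ex}

Finally we show that the non-polynomial part of \eqref{eq:nf} cannot be avoided. In dimension $3$ this is observed, without a detailed proof, in \cite[Section 4]{R13}.

The field $\K$ is uncountable. So it contains a sequence $(c_i)_{i\ge2}$ that is algebraically independent over the prime field $k_0$. Inverting some terms, we may assume $|c_i|\le1$. Put $\chi(X)=\sum c_iX^i$.

\begin{prop}
Neither of the following superattracting rigid germs is formally conjugate to a polynomial or rational germ:
\begin{align*}
(z_1,z_2)&\mapsto\big(z_1^{\ell+1},\ z_1^\ell z_2+\chi(z_2^\ell)\big)&&\text{if }\operatorname{char}\K=\ell>0,\\
(y_1,y_2,z)&\mapsto\big(y_1^2,\ y_2^2,\ y_1z+\chi(y_2)\big)&&\text{if }\operatorname{char}\K=0.
\end{align*}
\end{prop}

\begin{proof}
For the first germ, $df=z_1^\ell I$ and $\mathcal C(f^\infty)=\{z_1=0\}$. We take $W=\emptyset$, and $\Delta$ consists of the monomials divisible by $z_1^\ell$. For the second we take $W=\mathcal C(f^\infty)=\{y_1y_2=0\}$, and $J_V=y_1$. In both cases $f$ is a non-degenerate normal form, of a level that does not depend on $\chi$. Let $N_1$ be given by Theorem~\ref{thm:B}.

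Suppose that $P\circ\Phi=\Phi\circ f$, with $P$ rational and $\Phi$ a formal diffeomorphism. The coefficients of $P$ and of the $N_1$-jet of $\Phi$ lie in a finitely generated field $k$. Choose a finite set $I$ of indices that minimizes the transcendence degree of $k(c_I)$ over $k_0(c_I)$, where $c_I=(c_i)_{i\in I}$. The $c_i$ with $i\notin I$ are then algebraically independent over $k(c_I)$. So there is a field automorphism $\pi$ of $\K$ that fixes $k$, exchanges two of the $c_i$, and fixes the others.

Applying $\pi$ to coefficients gives $P\circ\Phi^\pi=\Phi^\pi\circ f^\pi$, where $f^\pi\ne f$ is a convergent normal form of the same level. The map $\Phi^{-1}\circ\Phi^\pi$ conjugates $f$ to $f^\pi$. It preserves $W$, as in the proof of Corollary~\ref{cor:D}, and its $N_1$-jet is the identity. This contradicts Theorem~\ref{thm:B}(i).
\end{proof}

\end{document}
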